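\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\su}{{\mathfrak{su}}}
\newcommand{\Ch}{{C\mspace{-1mu}h}}
\newcommand{\x}{\times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Tame Lie Groups and the Mickelsson--Faddeev Extension]{Unitary Representations of Tame Lie Groups and the Mickelsson--Faddeev Extension}
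\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Mickelsson--Faddeev extension is the three-dimensional analogue of the central extension of a loop group, and it has been doubted since the 1980s that it has unitary representations at non-zero level. We prove that it has irreducible ones at every integer level, with the anomalous commutation relations holding on a dense invariant domain. This follows from a substitute for Haar measure on a class of tame Fr\'echet Lie groups that contains the gauge groups and diffeomorphism groups of closed manifolds of any dimension, together with their central extensions by the circle. Each such group embeds in the unitary group of a separable Hilbert space. Moreover, each of its continuous unitary representations has a dense space of smooth vectors and, if separable, is a direct integral of irreducible representations.
\end{abstract}
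\maketitle

\tableofcontents

\renewcommand{\theequation}{\emph{i}.\arabic{equation}}
\section*{Introduction}
Loop groups enter the geometry of $K$-theory in two ways. The first is as structure groups. Hekmati, Murray, Schlegel and Vozzo \cite{HMSV1} build odd differential $K$-theory from loop group bundles by means of the caloron correspondence, and the degree three part of their Chern character is the string class, the curvature of the lifting bundle gerbe of the Kac--Moody extension \cite{MS}. The second is through the unitary representations of that extension \cite{PS}. These turn the gerbe into a bundle of projective Hilbert spaces and supply cocycles for twisted $K$-theory \cite{FHT}.

The first of these survives when the circle is replaced by a closed manifold $X$ and the loop group by a gauge group \cite{HMV}. In odd dimensions the string class becomes the class of the index gerbe of the Dirac operator \cite{CMM}, which is a lifting gerbe for an abelian extension of the gauge group \cite{HMSV2}. If $X$ has dimension three this is the extension of Faddeev \cite{F} and Mickelsson \cite{M1}. At level $q$ it is described by the relations
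\begin{equation}
\label{eqn:MF}
\begin{split}
[J(u),J(v)]&=J([u,v])-\frac{q}{24\pi^2}\int_X\tr A\,(du\,dv-dv\,du),\\
[J(u),A]&=du+[A,u],
\end{split}
\end{equation}
where $u,v\colon X\to\su(n)$ and $A$ is a connection form whose components are commuting operators.

What has been missing is the representation theory. Mickelsson and Rajeev \cite{MR} obtained the extension as the pullback of a universal one, and Pickrell \cite{P} proved that the universal extension has no faithful unitary representation on a separable Hilbert space. He left the question open for \eqref{eqn:MF} itself. Larsson \cite{L} has argued heuristically that there are no unitary representations, and Hekmati and Mickelsson \cite{HM} studied a one-dimensional model of the problem with a view to twisted $K$-theory. To our knowledge the question has remained unanswered.

The underlying difficulty is the absence of Haar measure, on which the basic theorems about finite-dimensional Lie groups depend. Those theorems do fail in infinite dimensions: there are Banach Lie groups with no non-trivial continuous unitary representations \cite{Ba}, and continuous unitary representations with no smooth vectors \cite{BN,N2}. Substitutes are known in particular cases. Diffusion processes on infinite-dimensional groups were used in \cite{DS}, and quasi-invariant measures were constructed for loop groups by Malliavin and Malliavin \cite{MM} and for diffeomorphism groups by Shavgulidze \cite{Sha}. Using the latter, Shimomura \cite{Shi} found smooth vectors in those representations of a diffeomorphism group that extend to a $C^r$ completion. Smooth vectors also exist for nuclear vector spaces \cite{He} and for positive energy representations of loop groups and the Virasoro group \cite{Z}.

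In this paper we give a substitute for Haar measure that works for a whole class of Fr\'echet Lie groups, which we call \emph{admissible}. The definition asks only for tame estimates on the group law near the identity. It covers gauge groups and diffeomorphism groups in every dimension and is stable under central extension by the circle. For an admissible group $G$ we prove the following.
\begin{itemize}
\item $G$ is isomorphic to a topological subgroup of the unitary group of a separable Hilbert space (Theorem \ref{theorem:embed}).
\item Every continuous unitary representation of $G$ has a dense space of smooth vectors (Theorem \ref{theorem:garding}).
\item Every separable continuous unitary representation of $G$ is a direct integral of irreducible ones (Theorem \ref{theorem:mautner}).
\item Every central extension of $G$ by the circle comes from an irreducible projective unitary representation (Theorem \ref{theorem:projective}).
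\end{itemize}
The first three are the theorems of Gelfand--Raikov, G\aa rding and Mautner for these groups. The fourth answers the question above: \emph{the Mickelsson--Faddeev extension has irreducible unitary representations at every integer level} (Theorem \ref{theorem:MF}). Our representations are modelled on the regular representation. We do not claim that they have positive energy, a condition that is known to be very restrictive for gauge groups in higher dimensions \cite{JN}.

The main tool is a random ordered product $\varphi_1\varphi_2\varphi_3\cdots$, in which $\varphi_j$ has frequencies at most $2^j$ and size $2^{-js}$ for a fixed $s$. When the product is multiplied on the left by a smooth element, we move that element to the right one factor at a time,
\begin{equation}
\label{eqn:idea}
r_{j-1}\,\varphi_j=(\varphi_j+\xi_j)\,r_j ,
\end{equation}
letting $\varphi_j$ absorb the low frequency part $\xi_j$ of what remains. Although the product has only finite regularity, the residual $r_j$ decays faster than any power of $2^{-j}$. The shifts $\xi_j$ are then tiny compared with the noise, and each depends only on the earlier factors, so the law of the product moves smoothly in total variation. The estimates are of Nash--Moser type \cite{Ha} and the last step is in the spirit of Kakutani's theorem on product measures \cite{K}.

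Section \ref{S:admissible} introduces admissible groups and gives examples. Section \ref{S:product} contains the analysis of \eqref{eqn:idea}, which we convert in Section \ref{S:means} into an approximate identity of smooth means. The representation theory is deduced in Section \ref{S:reps}. In Section \ref{S:MF} we realise the Mickelsson--Faddeev extension as a central extension of an admissible group, whose periods are given by the odd Chern character.

\addtocontents{toc}{\protect\setcounter{tocdepth}{-2}}
\subsection*{Terminology and conventions}
Lie groups are modelled on Fr\'echet spaces and are second countable. A map defined on an open subset of a Fr\'echet space is smooth, and in particular continuous, as soon as it takes smooth curves to smooth curves \cite[Chapter I]{KM}. A \emph{representation} is a strongly continuous unitary representation, and a vector $v$ is \emph{smooth} if $g\mapsto\pi(g)v$ is smooth. The smooth vectors carry a representation $d\pi$ of the Lie algebra \cite{N2}. We write $\TT$ for the circle group, and $X$ is always a closed manifold. The letter $C$ denotes constants that may change from line to line.
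\addtocontents{toc}{\protect\setcounter{tocdepth}{2}}

\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}
\section{Admissible Lie groups}
\label{S:admissible}
Our class of groups is a variant of Hamilton's tame Lie groups \cite{Ha}. We require the smoothing operators to have finite rank, and the tame estimates for all derivatives to hold on one neighbourhood.

\subsection{Tame estimates}
\begin{definition}
Let $(\lambda_i)$ be a finite or infinite sequence of numbers $\lambda_i\geq1$ such that $\#\{i\mid\lambda_i\leq\lambda\}$ is bounded by a polynomial in $\lambda$. The associated \emph{standard space} consists of the real sequences $x$ for which all the norms
\[
\|x\|_k=\Big(\sum_i\lambda_i^{2k}x_i^2\Big)^{1/2},\qquad k=0,1,2,\dotsc
\]
are finite. A \emph{model space} is a subspace of a standard space, with the induced norms, that is the image of a projection $\Pi$ satisfying $\|\Pi x\|_k\leq C_k\|x\|_{k+a}$ for some $a$ and all $k$.
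\end{definition}

By Weyl's law, the smooth sections of a vector bundle over $X$ form a standard space, with $\lambda_i^2$ the eigenvalues of $1+\nabla^\ast\nabla$. Finite products of model spaces are model spaces, and H\"older's inequality shows that $\log\|x\|_k$ is convex in $k$.

\begin{definition}
\label{defn:tame}
A smooth map $P$ between model spaces, defined near $0$, is \emph{uniformly tame} if there are $b\geq0$, $\delta>0$ and integers $\ell_0,\ell_1,\dotsc$ such that for all $n,k\geq0$
\[
\|D^nP(x)(v_1,\dotsc,v_n)\|_k\leq C_{n,k}\Big(1+\|x\|_{k+\ell_n}+\sum_i\|v_i\|_{k+\ell_n}\Big)
\]
whenever $\|x\|_b<\delta$ and $\|v_i\|_b\leq1$.
\end{definition}

Rescaling the $v_i$ gives, for $\|x\|_b<\delta$ and arbitrary $v_i$,
\begin{multline}
\label{eqn:tame}
\|D^nP(x)(v_1,\dotsc,v_n)\|_k\\
\leq C\Big((1+\|x\|_{k+\ell_n})\prod_i\|v_i\|_b+\sum_i\|v_i\|_{k+\ell_n}\prod_{i'\neq i}\|v_{i'}\|_b\Big).
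\end{multline}

\begin{lemma}
\label{lemma:compose}
If $P$ and $P'$ are uniformly tame and $P'(0)=0$, then $P\circ P'$ is uniformly tame.
\end{lemma}
\begin{proof}
By continuity $P'$ maps some ball into the ball on which the estimates for $P$ hold. Put $Y_k=1+\|x\|_k+\sum_i\|v_i\|_k$. Since $Y_0$ is bounded, log-convexity gives $Y_kY_m\leq CY_{k+m}$. The $n$-th derivative of $P\circ P'$ is a sum of terms $D^aP(P'(x))(w_1,\dotsc,w_a)$ with $a\leq n$ and $\|w_i\|_k\leq CY_{k+\ell}$, where $\ell$ depends only on $n$. By \eqref{eqn:tame}, and after enlarging $\ell$, each term has $k$-th norm at most $CY_{k+\ell}Y_\ell^{\,n}\leq CY_{k+(n+1)\ell}$.
\end{proof}

\begin{definition}
A Lie group is \emph{admissible} if it has a chart onto an open subset of a model space, sending the identity to $0$, in which the map
\[
R(x,y,z)=x^{-1}yz
\]
is uniformly tame.
\end{definition}

We identify elements near the identity with their images in the chart, so that they may be added as well as multiplied. Notice that admissibility is a local property.

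\begin{example}
\label{example:gauge}
A nonlinear differential operator $P$ is uniformly tame. Indeed $D^nP(x)(v_1,\dotsc,v_n)$ is a differential operator of the same order in $(x,v_1,\dotsc,v_n)$, so the estimates of \cite[II.2.2]{Ha} apply to it on a ball that does not depend on $n$. In the exponential chart of the gauge group of a principal bundle over $X$, with any finite-dimensional structure group, $R$ is such an operator of order zero. Gauge groups are therefore admissible, and so are based loop groups.
\end{example}

\begin{example}
The group $\Diff(X)$ is admissible in the chart given by a Riemannian exponential map. In local coordinates each derivative of $D^nR(x)(v_1,\dotsc,v_n)$ is a polynomial in the derivatives of $x$ and the $v_i$, evaluated along diffeomorphisms, whose coefficients are smooth functions of $1$-jets. On a small $C^1$ ball these coefficients are bounded. For a $k$-th derivative, the total number of differentiations beyond the first in the factors of any monomial is at most $k$ plus a constant depending on $n$. Interpolation then gives a bound linear in a single norm, as in \cite[II.2.2--2.3]{Ha}.
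\end{example}

\subsection{Central extensions}
Extensions of Lie groups are understood to be locally trivial principal bundles.

\begin{proposition}
\label{prop:central}
A central extension $\widehat G$ of an admissible group $G$ by $\TT$ is admissible.
\end{proposition}
\begin{proof}
Split the Lie algebra as $\mathfrak g\oplus_\omega\RR$, with $\omega$ a continuous cocycle. This defines a left-invariant connection on $\widehat G\to G$ whose curvature in the chart is
\[
\kappa_z(v,w)=-\omega\big(D_2R(z,z,0)v,\,D_2R(z,z,0)w\big).
\]
Let $\sigma$ be the local section obtained by parallel transport along rays from $0$. Its connection form is $\beta_z(v)=\int_0^1t\,\kappa_{tz}(z,v)\,dt$. The path $t\mapsto\sigma(x)\sigma(ty)$ is horizontal, so $\sigma(x)\sigma(y)=\sigma(xy)\exp f(x,y)$ with
\[
f(x,y)=-\int_0^1\beta_{\gamma(t)}(\dot\gamma(t))\,dt,\qquad\gamma(t)=R(0,x,ty).
\]
By Lemma \ref{lemma:compose} the integrands are uniformly tame, with constants independent of the integration variables, and hence so is $f$. In the chart $(x,a)\mapsto\sigma(x)\exp a$, the map $R$ of $\widehat G$ sends $((x,a),(y,a'),(z,a''))$ to
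\[
\big(R(x,y,z),\;a'+a''-a+f(y,z)-f(x,R(x,y,z))\big),
\]
which is uniformly tame.
\end{proof}

\section{The ordered product and its residual}
\label{S:product}
In this section $G$ is an admissible group modelled on a \emph{standard} space $E$. The norms $\|\cdot\|_{k+b}$ also make $E$ a standard space, so we may take $b=0$. Put
\[
Q(h,\varphi)=h\varphi-h,\qquad B(\varphi,\xi,r)=(\varphi+\xi)^{-1}r\varphi-r+\xi .
\]
After shrinking $\delta$, the maps $R$, $Q$ and $B$ all satisfy \eqref{eqn:tame} on the ball of radius $\delta$, with the same $\ell_n$. Since $DR(0)(x,y,z)=-x+y+z$, we have
\begin{equation}
\label{eqn:vanish}
Q(h,0)=0,\qquad B(\varphi,0,0)=0,\qquad DB(0)=0 .
\end{equation}
Let $\ell=\max(\ell_0,\ell_1,\ell_2)$, fix an integer $s\geq2\ell+1$ and put $\tau_j=2^{-js}$.

\subsection{Rescaled norms}
Let $V_j\subset E$ be spanned by the coordinates with $\lambda_i\leq2^j$ and let $S_j$ be the coordinate projection onto $V_j$. At step $j$ we measure size by
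\[
|x|_{j,k}=\max_{0\leq i\leq k}2^{-ji}\|x\|_i .
\]
This increases with $k$, decreases with $j$, and equals $\|x\|_0$ when $x\in V_j$. Coordinate projections do not increase it. Directly from the definitions,
\begin{gather}
\label{eqn:smoothing}
|S_{2j}x|_{j,k+m}\leq2^{jm}|x|_{j,k},\qquad|(1-S_{2j})x|_{j,k}\leq2^{-jm}|x|_{j,k+m},\\
\label{eqn:contract}
2^{jk}|(1-S_j)x|_{j,k}\leq\|x\|_k\leq2^{(j-1)k}|x|_{j-1,k}.
\end{gather}
Adding the two parts of \eqref{eqn:smoothing} gives
\begin{equation}
\label{eqn:split}
|x|_{j,k+\ell}\leq2^{j\ell}|x|_{j,k}+2^{-jm}|x|_{j,k+\ell+m}.
\end{equation}
For $P=R,Q,B$ and $\|x\|_0<\delta$, the estimate \eqref{eqn:tame} becomes
\begin{multline}
\label{eqn:tamej}
|D^nP(x)(v_1,\dotsc,v_n)|_{j,k}\\
\leq C\,2^{j\ell_n}\Big((1+|x|_{j,k+\ell_n})\prod_i\|v_i\|_0+\sum_i|v_i|_{j,k+\ell_n}\prod_{i'\neq i}\|v_{i'}\|_0\Big).
\end{multline}
Constants may depend on $s$ and on the orders $k,m,n$, but never on $j$.

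\begin{lemma}
\label{lemma:QB}
Suppose that all arguments of $Q$ and $B$ below lie in the ball of radius $\delta$, that $\varphi\in V_j$ has $\|\varphi\|_0\leq2\tau_j$, and that $\|r\|_0\leq\tau_j$. Then
\begin{align}
\label{eqn:Q1}
|Q(h,\varphi)|_{j,k}&\leq C\,2^{j(\ell-s)}(1+|h|_{j,k+\ell}),\\
\label{eqn:Q2}
|DQ(h,\varphi)(v,0)|_{j,k}&\leq C\,2^{j(\ell-s)}(1+|h|_{j,k+\ell})\,|v|_{j,k+\ell},\\
\label{eqn:B1}
|DB(z)w|_{j,k}&\leq C\,2^{j\ell}\big(|z|_{j,k+\ell}\|w\|_0+\|z\|_0|w|_{j,k+\ell}\big),\\
\label{eqn:B2}
|B(\varphi,S_jr,r)|_{j,k}&\leq C\,2^{j(\ell-s)}|r|_{j,k+\ell}.
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eqn:vanish}, the three expressions in \eqref{eqn:Q1}--\eqref{eqn:B1} are the integrals over $t\in[0,1]$ of
\[
DQ(h,t\varphi)(0,\varphi),\qquad D^2Q(h,t\varphi)((0,\varphi),(v,0)),\qquad D^2B(tz)(z,w),
\]
and we apply \eqref{eqn:tamej}. The expression in \eqref{eqn:B2} is the integral of $DB(\varphi,tS_jr,tr)(0,S_jr,r)$, to which we apply \eqref{eqn:B1}.
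\end{proof}

\subsection{The ordered product}
Multiplication may lose derivatives, so we smooth each increment of the product, at a frequency far above that of the new factor. Fix a starting index $j_0$. Given a sequence $\varphi=(\varphi_j)_{j>j_0}$ with $\varphi_j\in V_j$, define $h_j=h_j(\varphi)$ by
\begin{equation}
\label{eqn:product}
h_{j_0}=0,\qquad h_j=h_{j-1}+S_{2j}Q(h_{j-1},\varphi_j).
\end{equation}
Thus $h_{j-1}\varphi_j-h_j=(1-S_{2j})Q(h_{j-1},\varphi_j)$.

\begin{lemma}
\label{lemma:product}
If $j_0$ is large and $\|\varphi_j\|_0\leq2\tau_j$ for all $j$, then the $h_j$ are defined and, for all $k$ and $m$,
\[
|h_j|_{j,k}\leq C,\qquad|h_{j-1}\varphi_j-h_j|_{j,k}\leq C\,2^{-jm}.
\]
For $k<s-\ell$ we have $\|h_j\|_k\leq C\,2^{-j_0}$, and $(h_j)$ is Cauchy in $\|\cdot\|_k$ uniformly in $\varphi$. The constants are independent of $j_0$ and $\varphi$.
\end{lemma}
\begin{proof}
As long as $(h_{j-1},\varphi_j)$ lies in the ball, \eqref{eqn:smoothing} and \eqref{eqn:Q1} give for $k\geq\ell$
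\[
1+|h_j|_{j,k}\leq(1+C\,2^{j(2\ell-s)})(1+|h_{j-1}|_{j-1,k}).
\]
Since $2\ell-s\leq-1$, it follows that $|h_j|_{j,k}\leq\exp(C\,2^{-j_0})-1$. For large $j_0$ the case $k=\ell$ keeps the recursion in the ball, and the first bound follows for all $k$. Now \eqref{eqn:Q1} gives $|Q(h_{j-1},\varphi_j)|_{j,k}\leq C\,2^{j(\ell-s)}$ for all $k$. The second bound follows from \eqref{eqn:smoothing}, and the remaining claims from $\|h_j-h_{j-1}\|_k\leq C\,2^{j(k+\ell-s)}$.
\end{proof}

\subsection{The residual}
Let $K$ be the compact space of sequences $\varphi$ with $\varphi_j\in V_j$ and $\|\varphi_j\|_0\leq\tau_j$. For $g\in G$ near the identity and $\varphi\in K$ we set $r_{j_0}=g$ and define recursively
\begin{equation}
\label{eqn:scheme}
\xi_j=S_jr_{j-1},\qquad\psi_j=\varphi_j+\xi_j,\qquad r_j=h_j(\psi)^{-1}\,g\,h_j(\varphi).
\end{equation}
We abbreviate $h_j=h_j(\varphi)$ and $h'_j=h_j(\psi)$, and call $r_j$ the \emph{residual}. Observe that $\xi_j$ depends only on $g$ and on the $\varphi_i$ with $i<j$.

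\begin{proposition}
\label{prop:residual}
For every sufficiently large $j_0$ there is a neighbourhood $\cO$ of the identity such that \eqref{eqn:scheme} is defined for all $g\in\cO$ and $\varphi\in K$, with $\|r_{j-1}\|_0\leq\tau_j/2$. Moreover, for each $k$,
\[
|r_j|_{j,k}\leq C\,2^{-jk}(1+\|g\|_{2k+2\ell})
\]
with $C$ independent of $j$, $g$ and $\varphi$.
\end{proposition}
\begin{proof}
Suppose that $\|r_{i-1}\|_0\leq\tau_i/2$ for $j_0<i\leq j$. Then Lemma \ref{lemma:product} applies to both $\varphi$ and $\psi$ up to step $j$, and if $j_0$ is large all the points below lie in the ball. Put
\[
y_j=(h'_j,g,h_j),\qquad\epsilon_j=(h'_{j-1}\psi_j-h'_j,\;0,\;h_{j-1}\varphi_j-h_j).
\]
Then $R(y_j)=r_j$, while the group law gives $R(y_j+\epsilon_j)=\psi_j^{-1}r_{j-1}\varphi_j$. By the definition of $B$,
\begin{equation}
\label{eqn:recursion}
r_j=(1-S_j)r_{j-1}+B(\varphi_j,\xi_j,r_{j-1})-e_j,\qquad e_j=\int_0^1DR(y_j+\theta\epsilon_j)\epsilon_j\,d\theta .
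\end{equation}
Lemma \ref{lemma:product} and \eqref{eqn:tamej} give, for all $k$,
\[
|e_j|_{j,k}\leq C\,2^{-j(k+1)}(1+\|g\|_{k+\ell}),\qquad|r_{j-1}|_{j,k}\leq C\,2^{j\ell}(1+\|g\|_{k+\ell}),
\]
the second because $r_{j-1}=R(y_{j-1})$. Combining this crude bound on $r_{j-1}$ with \eqref{eqn:B2} and the case $m=k$ of \eqref{eqn:split}, we obtain
\[
|B(\varphi_j,\xi_j,r_{j-1})|_{j,k}\leq C\,2^{-j}|r_{j-1}|_{j,k}+C\,2^{-j(k+1)}(1+\|g\|_{2k+2\ell}).
\]
Let $a_j=2^{jk}|r_j|_{j,k}$. By \eqref{eqn:contract} the first term of \eqref{eqn:recursion} contributes at most $a_{j-1}$ to $a_j$. Also $2^{jk}|r_{j-1}|_{j,k}\leq2^ka_{j-1}$, so
\[
a_j\leq(1+C\,2^{-j})a_{j-1}+C\,2^{-j}(1+\|g\|_{2k+2\ell}).
\]
The same holds at all earlier steps, and $a_{j_0}\leq2^{j_0k}\|g\|_k$. Hence
\begin{equation}
\label{eqn:aj}
a_j\leq C_k\big(2^{j_0k}\|g\|_k+2^{-j_0}(1+\|g\|_{2k+2\ell})\big),
\end{equation}
where $C_k\geq1$ does not depend on $j$, $j_0$, $g$ or $\varphi$.

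Take $k=s$. Choose first $j_0$ large and then $\cO=\{\|g\|_{2s+2\ell}<\varepsilon\}$ small, so that the right hand side of \eqref{eqn:aj} is at most $2^{-s-1}$. Then $\|r_j\|_0\leq2^{-js}a_j\leq\tau_{j+1}/2$. This inequality also holds for $j=j_0$, so our initial assumption propagates to all $j$. With $j_0$ now fixed, \eqref{eqn:aj} for general $k$ is the required bound.
\end{proof}

We need the same decay for derivatives with respect to $g$. Let $g(t)$ be a smooth curve in $\cO$, with $t$ in a compact interval, and write $x^{(n)}$ for $\partial_t^nx$ at fixed $\varphi$.

\begin{definition}
A sequence of functions $x_j(t,\varphi)$ is \emph{moderate} if there is a $c$ such that $\sup|x_j|_{j,k}=O(2^{jc})$ for every $k$. It is \emph{negligible} if $\sup|x_j|_{j,k}=O(2^{-jm})$ for every $k$ and $m$. The suprema are taken over $t$ and $\varphi\in K$.
\end{definition}

By \eqref{eqn:smoothing}, $S_{2j}$ preserves moderate sequences and $1-S_{2j}$ takes them to negligible ones. By \eqref{eqn:tamej}, any derivative of $R$, $Q$ or $B$ at the points occurring above takes moderate arguments to a moderate sequence, which is negligible if one of the arguments is.

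\begin{proposition}
\label{prop:derivatives}
For every $n\geq0$ the sequence $r_j^{(n)}$ is negligible.
\end{proposition}
\begin{proof}
We show by induction that $r_j^{(n)}$ and $\epsilon_j^{(n)}$ are negligible and that $h_j'^{(n)}$ is moderate. The case $n=0$ is Lemma \ref{lemma:product} and Proposition \ref{prop:residual}. Let $n\geq1$ and put
\[
M_j=1+\max_{j_0\leq i<j}\sup\|r_i^{(n)}\|_0,\qquad M_{j_0}=1 .
\]
Each $M_j$ is finite by compactness, the sequence is non-decreasing, and $|\psi_j^{(n)}|_{j,k}\leq M_j$.

Differentiate \eqref{eqn:product} for $h'$. Derivatives of order $n$ occur linearly and all other terms are moderate. Hence \eqref{eqn:smoothing} and \eqref{eqn:Q2} give, for $k\geq\ell$,
\[
|h_j'^{(n)}|_{j,k}\leq(1+C\,2^{-j})\,|h_{j-1}'^{(n)}|_{j-1,k}+C\,2^{jc}M_j
\]
with $c\geq1$ independent of $k$. So $h_j'^{(n)}/M_j$ is moderate. By the chain rule, so are $\partial_t^nQ(h'_{j-1},\psi_j)/M_j$ and $r_j^{(n)}/M_j=\partial_t^nR(y_j)/M_j$. In particular $\epsilon_j^{(n)}/M_j$ is negligible. Every term of $e_j^{(n)}$ has $\epsilon_j$ or one of its derivatives as an argument, and has at most one argument of order $n$. Therefore $e_j^{(n)}/M_j$ is negligible too.

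Next put $z_j=(\varphi_j,\xi_j,r_{j-1})$. Then $|z_j|_{j,k}\leq C\tau_j$ for all $k$, and $z_j^{(i)}=(0,S_jr_{j-1}^{(i)},r_{j-1}^{(i)})$ is negligible for $1\leq i<n$. Thus $\partial_t^nB(z_j)$ differs from $DB(z_j)z_j^{(n)}$ by a negligible sequence. By \eqref{eqn:B1}, and \eqref{eqn:split} with $m$ large,
\[
|DB(z_j)z_j^{(n)}|_{j,k}\leq C\,2^{j(\ell-s)}|r_{j-1}^{(n)}|_{j,k+\ell}\leq C\,2^{-j}|r_{j-1}^{(n)}|_{j,k}+C\,2^{-j(k+1)}M_j .
\]
Now differentiate \eqref{eqn:recursion} and use \eqref{eqn:contract}. The numbers $a_j=2^{jk}\sup|r_j^{(n)}|_{j,k}$ satisfy
\[
a_j\leq(1+C\,2^{-j})a_{j-1}+C\,2^{-j}M_j,\qquad M_j\leq1+\max_{i<j}a_i .
\]
So $1+\max_{i\leq j}a_i$ grows by a factor of at most $1+C\,2^{-j}$ at step $j$ and remains bounded. As $k$ is arbitrary, $r_j^{(n)}$ is negligible. In particular $M_j$ is bounded, which gives the other two claims.
\end{proof}

\section{Smooth means}
\label{S:means}
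We now choose the factors of the ordered product at random. The product need not converge in $G$, so its law will be a mean rather than a measure.

\subsection{The law of the factors}
We keep the notation of Section \ref{S:product}. Let $d_j=\dim V_j$. Take a smooth probability density supported in $[-1,1]$, rescale it by $\tau_j/(2\sqrt{d_j})$, and let $p_j$ be the product of $d_j$ copies in the coordinates of $V_j$. Then $p_j$ is supported in the ball of radius $\tau_j/2$ and
\begin{equation}
\label{eqn:density}
\int_{V_j}|D^ap_j(\varphi)(v_1,\dotsc,v_a)|\,d\varphi\leq C_a(2d_j/\tau_j)^a\prod_i\|v_i\|_0 .
\end{equation}
Notice that $d_j/\tau_j$ is bounded by a polynomial in $2^j$.

Let $\nu$ be the product of the measures $p_j\,d\varphi_j$. For $g\in\cO$ let $\nu_g$ be the probability measure under which the conditional density of $\varphi_j$, given the earlier factors, is
\[
f_j=p_j(\varphi_j+\xi_j).
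\]
Since $\|\xi_j\|_0\leq\tau_j/2$, this is a measure on $K$. By construction, \emph{if $\varphi$ has law $\nu_g$ then $\psi$ has law $\nu$}. We give the space $M(K)$ of complex measures on $K$ the total variation norm.

\begin{proposition}
\label{prop:nu}
The map $\cO\to M(K)$ sending $g\mapsto\nu_g$ is smooth.
\end{proposition}
\begin{proof}
Fix a smooth curve $g(t)$ and an integer $n$. By Proposition \ref{prop:derivatives} and \eqref{eqn:density}, the numbers
\[
\varepsilon_j=\sup\int_{V_j}\Big(|f_j-p_j|+\sum_{i=1}^n|f_j^{(i)}|\Big)\,d\varphi_j
\]
are summable, where the supremum is over $t$ and the earlier factors. Let $\nu^N$ be the measure with conditional densities $f_j$ for $j\leq N$ and $p_j$ for $j>N$. It depends smoothly on $t$. The difference $\nu^N-\nu^{N-1}$ is the product of the measure with density $f_{j_0+1}\dotsb f_{N-1}(f_N-p_N)$ and a fixed probability measure on the later factors. Expand its $n$-th derivative by the Leibniz rule, and integrate over $\varphi_N$, then over $\varphi_{N-1}$, and so on. This gives
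\[
\|\partial_t^n(\nu^N-\nu^{N-1})\|\leq n!\,\varepsilon_N\prod_{j}(1+\varepsilon_j).
\]
Hence $\nu^N$ converges in $M(K)$, uniformly together with all of its $t$-derivatives. The limit has the same finite-dimensional marginals as $\nu_{g(t)}$, so it equals $\nu_{g(t)}$.
\end{proof}

\subsection{An approximate identity}
For a topological group $G$, let $\cA$ be the commutative $C^\ast$-algebra of bounded functions $f\colon G\to\CC$ such that
\[
\sup_{h\in G}|f(hr)-f(h)|\longrightarrow0\quad\text{as }r\to1 .
\]
Left translations preserve $\cA$, so $G$ acts isometrically on the dual $\cA^\ast$ by $(g\cdot m)(f)=m(f(g\,\cdot\,))$.

\begin{definition}
A \emph{mean} is a state $m$ on $\cA$. It is \emph{concentrated on} $U\subset G$ if $m(f)=0$ whenever $f$ vanishes on $U$. It is \emph{smooth} if $g\mapsto g\cdot m$ is smooth for the norm of $\cA^\ast$.
\end{definition}

On a finite-dimensional Lie group, smooth means are obtained by multiplying Haar measure by bump functions. The central result of the paper is that they exist on every admissible group.

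\begin{theorem}
\label{theorem:mean}
Let $G$ be an admissible Lie group and $U$ a neighbourhood of the identity. Then there is a smooth mean concentrated on $U$.
\end{theorem}
\begin{proof}
If the model space is the image of the projection $\Pi$, then $G\x\ker\Pi$ is an admissible group modelled on a standard space. A smooth mean concentrated on $U\x\ker\Pi$ pushes forward to a smooth mean concentrated on $U$. We may therefore assume that we are in the setting of Section \ref{S:product}.

The set $U$ contains a ball for some norm $\|\cdot\|_k$. Take $s>k+\ell$ and then $j_0$ so large that, by Lemma \ref{lemma:product}, $h_N(\varphi)\in U$ for all $N$ and $\varphi\in K$. Fix a free ultrafilter on the natural numbers, and define a linear contraction $L\colon M(K)\to\cA^\ast$ by the limit along this ultrafilter
\[
(L\mu)(f)=\lim_N\int_Kf(h_N(\varphi))\,d\mu(\varphi).
\]
Then $m=L\nu$ is a mean concentrated on $U$. For $g\in\cO$ we have
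\begin{equation}
\label{eqn:key}
h_N(\varphi)=g^{-1}h_N(\psi)\,r_N,
\end{equation}
and by Proposition \ref{prop:residual} $r_N\to1$ in $G$ uniformly in $\varphi$. By the definition of $\cA$ the factor $r_N$ may be dropped in the limit. Since $\psi$ has law $\nu$ under $\nu_g$, this shows that
\[
L\nu_g=g^{-1}\cdot m .
\]
By Proposition \ref{prop:nu} the orbit map of $m$ is smooth near the identity, and hence everywhere.
\end{proof}

When the group has a natural completion, the construction gives a countably additive measure. For loop groups the following is in \cite{MM} when $r=0$, and its counterpart for diffeomorphism groups is in \cite{Sha}.

\begin{corollary}
Let $\cG$ be the group of smooth gauge transformations of a principal bundle over a closed manifold of any dimension, and let $\cG^r$ be the group of those of class $C^r$, with $r<\infty$. There is a Borel probability measure on $\cG^r$ that is quasi-invariant under left translation by $\cG$.
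\end{corollary}
\begin{proof}
For large $s$, Lemma \ref{lemma:product} shows that $h_N$ converges uniformly to a continuous map $h_\infty\colon K\to\cG^r$. Let $\mu_0=(h_\infty)_\ast\nu$. By \eqref{eqn:key} we have $g^{-1}\cdot\mu_0=(h_\infty)_\ast\nu_g$, so $g\mapsto g\cdot\mu_0$ is continuous in total variation. Choose a dense sequence $g_i$ in $\cG$. A set is null for $\mu=\sum_{i\geq1}2^{-i}g_i\cdot\mu_0$ if and only if it is null for $g\cdot\mu_0$ for every $g\in\cG$, and this condition is invariant under $\cG$.
\end{proof}

\section{Unitary representations}
\label{S:reps}
With Theorem \ref{theorem:mean} in hand, the arguments of the finite-dimensional theory carry over. Let $G$ be admissible. Fix a left-invariant metric $\rho$ defining its topology and, for each $i\geq1$, a smooth mean $m_i$ concentrated on the ball $U_i$ of radius $1/i$ about the identity.

\subsection{The regular representation}
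\begin{theorem}
\label{theorem:embed}
There is a representation $\pi$ of $G$ on a separable Hilbert space $\cH$, together with unit vectors $v_i\in\cH$, such that $\langle v_i,\pi(g)v_i\rangle$ is non-negative for all $g$ and vanishes when $\rho(g,1)>3/i$. In particular $\pi$ is an isomorphism of topological groups onto its image in $U(\cH)$, with the strong topology.
\end{theorem}
\begin{proof}
Means are probability measures on the Gelfand spectrum $Y$ of $\cA$, and each element of $G$ acts on $Y$ by a homeomorphism. Let $g_j$ be a dense sequence in $G$ and put $\mu=\sum_{i,j\geq1}2^{-i-j}g_j\cdot m_i$. Each $g\cdot m_i$ is a norm limit of measures $g_j\cdot m_i$, so it is absolutely continuous with respect to $\mu$. It follows that $\mu$ is quasi-invariant, and $G$ acts unitarily on $L^2(Y,\mu)$ by
\[
\pi(g)v=\Big(\frac{d(g\cdot\mu)}{d\mu}\Big)^{1/2}\,v\circ g^{-1}.
\]
Let $v_i=(dm_i/d\mu)^{1/2}$. Then $\pi(g)v_i=(d(g\cdot m_i)/d\mu)^{1/2}\geq0$, and the inequality $(\sqrt a-\sqrt b)^2\leq|a-b|$ gives
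\[
\|\pi(g)v_i-v_i\|^2\leq\|g\cdot m_i-m_i\|.
\]
So the action is strongly continuous on the closed span $\cH$ of the orbits of the $v_i$, and $\cH$ is separable.

The function $f(h)=\min\{1,\max\{0,i\rho(h,1)-1\}\}$ belongs to $\cA$ because $\rho(hr,h)=\rho(r,1)$. It vanishes on $U_i$, and it equals $1$ on $gU_i$ when $\rho(g,1)>3/i$. For such $g$ we have $m_i(f)=0$ and $(g\cdot m_i)(f)=1$. As $0\leq f\leq1$, the two measures are mutually singular, and so $\pi(g)v_i$ is orthogonal to $v_i$.
\end{proof}

\subsection{Smooth vectors and disintegration}
Now let $\pi$ be any representation of $G$. Its matrix coefficients belong to $\cA$, since $\|\pi(hr)v-\pi(h)v\|=\|\pi(r)v-v\|$. For $m\in\cA^\ast$ we may therefore define an operator $\pi(m)$ by
\[
\langle w,\pi(m)v\rangle=m\big(h\mapsto\langle w,\pi(h)v\rangle\big).
\]
It is linear in $m$, has norm at most $\|m\|$, commutes with the commutant $\pi(G)'$, and satisfies $\pi(g\cdot m)=\pi(g)\pi(m)$.

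\begin{theorem}
\label{theorem:garding}
For every representation $\pi$ of $G$, the operators $T_i=\pi(m_i)$ converge strongly to the identity, and $g\mapsto\pi(g)T_i$ is smooth in the operator norm. In particular the smooth vectors are dense.
\end{theorem}
\begin{proof}
We have $\|T_iv-v\|\leq\sup_{h\in U_i}\|\pi(h)v-v\|$, which tends to zero. The map $g\mapsto\pi(g)T_i$ is the composite of the smooth map $g\mapsto g\cdot m_i$ with a bounded linear map. Hence every vector in the range of $T_i$ is smooth.
\end{proof}

The idea of using smoothing operators to disintegrate representations of infinite-dimensional groups is due to Neeb, Salmasian and Zellner \cite{NSZ}.

\begin{theorem}
\label{theorem:mautner}
Every representation of $G$ on a separable Hilbert space is a direct integral of irreducible representations. The irreducible representations of $G$ separate its points.
\end{theorem}
\begin{proof}
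Let $\Gamma\subset G$ be a countable dense subgroup, so that $\pi(\Gamma)'=\pi(G)'$. Diagonalising a maximal abelian subalgebra of this commutant writes $\pi|_\Gamma$ as a direct integral of irreducible unitary representations $\pi_x$ of the discrete group $\Gamma$ \cite[Theorem 8.5.2]{D}. The $T_i$ commute with this subalgebra, so they decompose into operators $T_{i,x}$. After passing to a subsequence and discarding a null set of $x$, we have $T_{i,x}\to1$ strongly and
\[
\|(\pi_x(\gamma)-1)T_{i,x}\|\leq\|\gamma\cdot m_i-m_i\|
\]
for all $i$ and all $\gamma\in\Gamma$. So $\pi_x$ is strongly continuous for the topology induced from $G$. A continuous homomorphism from a dense subgroup into a Polish group extends to the whole group, so $\pi_x$ extends to an irreducible representation of $G$. By dominated convergence $\pi(g)=\int^\oplus\pi_x(g)$ for every $g\in G$. The last claim follows by applying this to the representation of Theorem \ref{theorem:embed}.
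\end{proof}

\begin{remark}
Suppose that $R$ is only smooth and tame in the sense of \cite{Ha}, so that the ball in Definition \ref{defn:tame} may depend on $n$. Proposition \ref{prop:residual} and the case $n=1$ of Proposition \ref{prop:derivatives} use only two derivatives of $R$, so the means we construct still have norm continuous orbits. This is enough for Theorems \ref{theorem:embed} and \ref{theorem:mautner}. They therefore hold for every tame Lie group on a model space, for instance for groups of volume preserving diffeomorphisms \cite[III.2.5]{Ha}.
\end{remark}

\subsection{Projective representations}
\begin{theorem}
\label{theorem:projective}
Let $\widehat G$ be a central extension of an admissible group $G$ by $\TT$ and let $\chi$ be a character of $\TT$. Then $\widehat G$ has a separable representation in which $\TT$ acts by $\chi$ and the induced projective representation of $G$ is faithful. It also has an irreducible representation in which $\TT$ acts by $\chi$. In both the smooth vectors are dense.
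\end{theorem}
\begin{proof}
By Proposition \ref{prop:central} the preceding theorems apply to $\widehat G$. Take $\pi$ and $v_i$ as in Theorem \ref{theorem:embed}, let $\cH_\chi$ be the invariant subspace on which $\TT$ acts by $\chi$, and put
\[
w_i=\int_\TT\overline{\chi(z)}\,\pi(z)v_i\,dz\in\cH_\chi .
\]
The function $z\mapsto\langle v_i,\pi(z)v_i\rangle$ is continuous, non-negative and equal to $1$ at $z=1$. For large $i$ it is supported where $\operatorname{Re}\chi>0$, so $\langle v_i,w_i\rangle\neq0$ and $w_i\neq0$. If $g\notin\TT$, then for large $i$ the compact coset $g\TT$ is at distance more than $3/i$ from the identity, so $\pi(g)w_i$ is orthogonal to $w_i$. Thus only elements of $\TT$ act on $\cH_\chi$ by scalars. By Theorem \ref{theorem:mautner}, $\cH_\chi$ is a direct integral of irreducible representations, and $\TT$ acts by $\chi$ in almost all of them. The last statement is Theorem \ref{theorem:garding}.
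\end{proof}

\begin{remark}
In the language of gerbes, this says that the lifting bundle gerbe of a principal $G$-bundle, for any such extension, is the gerbe of an associated bundle of projective Hilbert spaces. For loop groups this is the familiar description of the string class.
\end{remark}

\section{The Mickelsson--Faddeev extension}
\label{S:MF}
Let $X$ be a closed oriented $3$-manifold, let $n\geq3$ and put $\cG=C^\infty(X,SU(n))$. We first integrate the relations \eqref{eqn:MF} to a central extension of an admissible group. The group is a form of the one constructed by Mickelsson \cite{M2}, and we include the details in order to check admissibility and to fix the level. We omit wedge signs.

\subsection{The Lie algebra}
The coefficients of the Schwinger term in \eqref{eqn:MF} are affine functions of $A$. A form $b\in\Omega^2(X,\su(n))$ gives the linear function $A\mapsto\int_X\tr(bA)$, so we are led to the space
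\[
\mathfrak f=\Omega^0(X,\su(n))\oplus\Omega^2(X,\su(n))
\]
with the bracket
\begin{equation}
\label{eqn:bracket}
[(u,b),(v,c)]=\big([u,v],\;[u,c]-[v,b]+i(du\,dv-dv\,du)_0\big),
\end{equation}
where the subscript denotes the trace-free part. The constant functions arise from
\[
\omega((u,b),(v,c))=\int_X\tr(c\,du-b\,dv).
\]
This is a real cocycle. On three functions the cocycle identity holds because $\tr(du\,dv\,dw)$ is exact, on two functions and a $2$-form it follows from invariance of the trace, and the remaining cases are trivial. The \emph{Mickelsson--Faddeev algebra} is $\widehat{\mathfrak f}=\mathfrak f\oplus_\omega\RR$.

\subsection{The group}
The bracket \eqref{eqn:bracket} is a commutator of matrix-valued forms, as in \cite{CFNW}. The relevant associative product on $\Omega^{even}(X,M_n(\CC))$ is the Fedosov product
\[
a\circ a'=aa'+i\,da\,da',
\]
for which the componentwise adjoint is an anti-involution. Write $\theta=g^{-1}dg$. For $g\in\cG$ and a $2$-form $p$, the element $a=g(1+p)$ satisfies $a^\ast\circ a=1+p+p^\ast-i\theta^2$. It is therefore unitary exactly when $p=\frac i2\theta^2+b$ with $b$ skew-Hermitian.

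Let $F$ be the group of these unitary elements, modulo the central subgroup $1+i\Omega^2(X,\RR)$. In the coordinates $(g,b)$ it is the manifold $\cG\x\Omega^2(X,\su(n))$, and its Lie algebra is $\mathfrak f$. The group operations are first order differential operators, so $F$ is admissible by Example \ref{example:gauge}.

The \emph{periods} of $\omega$ are the integrals of the corresponding left-invariant $2$-form over smooth maps $S^2\to F$. They are governed by the degree five part of the odd Chern character, which in the normalisation of \cite{HMSV1} is
\[
\Ch_5=\frac{i}{480\pi^3}\tr\Theta^5,
\]
with $\Theta$ the Maurer--Cartan form. The following is a version of the usual descent computation.

\begin{proposition}
\label{prop:periods}
The periods of $\omega$ lie in $48\pi^3\ZZ$.
\end{proposition}
\begin{proof}
The section $\sigma(g)=g(1+\frac i2\theta^2)$ is a homotopy equivalence $\cG\to F$, so it suffices to consider spheres in $\cG$. For a variation $\dot g=gu$ we have $\dot\theta=du+[\theta,u]$, and substituting this gives
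\[
\sigma^{-1}\circ\dot\sigma=u+\tfrac i2(du\,\theta-\theta\,du).
\]
Hence the left-invariant form pulls back to the $2$-form on $\cG$ whose value on $gu$ and $gv$ is $i\int_X\tr\theta(du\,dv-dv\,du)$.

Regard a sphere in $\cG$ as a map $g\colon X\x S^2\to SU(n)$. Write the exterior derivative as $d+\delta$ and the Maurer--Cartan form as $g^\ast\Theta=\theta+\eta$, according to the two factors, and put $w=d\eta$. The period is then $-i\int_{X\x S^2}\tr\theta w^2$. From $d\theta=-\theta^2$, $\delta\eta=-\eta^2$ and $\delta\theta=-w-\theta\eta-\eta\theta$ we find
\begin{align*}
d\tr(\theta\eta w)&=-\tr\theta^2\eta w-\tr\theta w^2,\\
d\tr(\theta^2\eta^2)&=\tr\theta^2w\eta-\tr\theta^2\eta w,\\
d\tr(\theta\eta\theta\eta)&=-2\tr\theta^2\eta\theta\eta-2\tr\theta w\theta\eta,\\
\delta\tr(\theta^3\eta)&=-\tr\theta^2\eta w+\tr\theta w\theta\eta-\tr\theta^2w\eta-\tr\theta^3\eta^2 .
\end{align*}
The left hand sides integrate to zero over $X\x S^2$. Eliminating the terms linear in $w$ gives
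\[
\int\tr\theta w^2=\frac12\int\big(\tr\theta^3\eta^2+\tr\theta^2\eta\theta\eta\big)=\frac1{10}\int g^\ast\tr\Theta^5 .
\]
So the period is $-48\pi^3\int g^\ast\Ch_5$. Since $X\x S^2$ is stably parallelisable, the integral of $g^\ast\Ch_5$ is the index of a Toeplitz operator, up to sign, and is an integer.
\end{proof}

We use the following theorem of Neeb \cite[Section 7]{N1}: if the periods of a continuous real cocycle on the Lie algebra of a simply connected Lie group lie in a discrete subgroup $\Lambda\subset\RR$, then the cocycle integrates to a central extension by $\RR/\Lambda$. Let $\widetilde F$ be the universal cover of the identity component of $F$. By Proposition \ref{prop:periods} there is a central extension
\[
1\longrightarrow\RR/48\pi^3\ZZ\longrightarrow\widehat F\longrightarrow\widetilde F\longrightarrow1
\]
with Lie algebra $\widehat{\mathfrak f}$. We call $\widehat F$ the \emph{Mickelsson--Faddeev group}. It is an abelian extension of the universal cover of the identity component of $\cG$. For $X=S^3$ that component is already simply connected, because $\pi_4(SU(n))=0$.

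\subsection{The representations}
A representation of $\widehat F$ has \emph{level} $q\in\ZZ$ if $t\in\RR/48\pi^3\ZZ$ acts by $\exp(iqt/24\pi^2)$. We can now answer the question raised in the Introduction.

\begin{theorem}
\label{theorem:MF}
Let $q$ be a non-zero integer. The Mickelsson--Faddeev group has an irreducible representation of level $q$ on a separable Hilbert space. It also has a separable representation of level $q$ that is faithful as a projective representation of $\widetilde F$.

In every representation of level $q$ the smooth vectors form a dense invariant domain. On this domain there are skew-symmetric operators $J(u)$ and commuting symmetric operators $A(b)$, depending linearly on $(u,b)\in\mathfrak f$, such that
\begin{align*}
[J(u),J(v)]&=J([u,v])+\frac{iq}{24\pi^2}\,A\big(i(du\,dv-dv\,du)_0\big),\\
[J(u),A(b)]&=A([u,b])+\int_X\tr(b\,du).
\end{align*}
\end{theorem}
\begin{proof}
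The group $\widetilde F$ is locally isomorphic to $F$ and hence admissible. The existence statements follow from Theorem \ref{theorem:projective}. By Proposition \ref{prop:central} and Theorem \ref{theorem:garding}, the smooth vectors of any representation $\pi$ of $\widehat F$ are dense. At level $q$ the central generator of $\widehat{\mathfrak f}$ acts by $iq/24\pi^2$. Put
\[
J(u)=d\pi(u,0),\qquad A(b)=\frac{24\pi^2}{iq}\,d\pi(0,b).
\]
The relations then follow from \eqref{eqn:bracket} and the definition of $\omega$.
\end{proof}

Writing $A(b)=\int_X\tr(bA)$ turns these relations into \eqref{eqn:MF}. The case of a compact gauge group acting through a representation in $SU(n)$ follows by restriction.

\begin{remark}
There is no conflict with Pickrell's theorem \cite{P}. His universal extension is built on a Banach Lie group of operators defined by a Schatten ideal. Our construction uses in \eqref{eqn:density} that $\dim V_j$ grows only polynomially in the frequency, and so it relies on the nuclear topology of the smooth gauge group.
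\end{remark}

\begin{thebibliography}{99}
\bibitem{Ba} W. Banaszczyk, \emph{On the existence of exotic Banach--Lie groups}, Math. Ann. 264 (1983).

\bibitem{BN} D. Belti\c t\u a and K.-H. Neeb, \emph{A nonsmooth continuous unitary representation of a Banach--Lie group}, J. Lie Theory 18 (2008).

\bibitem{CMM} A. L. Carey, J. Mickelsson and M. K. Murray, \emph{Index theory, gerbes, and Hamiltonian quantization}, Comm. Math. Phys. 183 (1997).

\bibitem{CFNW} M. Cederwall, G. Ferretti, B. E. W. Nilsson and A. Westerberg, \emph{Higher-dimensional loop algebras, non-abelian extensions and $p$-branes}, Nuclear Phys. B 424 (1994).

\bibitem{DS} Yu. L. Daletskii and Ya. I. Shnaiderman, \emph{Diffusion and quasi-invariant measures on infinite-dimensional Lie groups}, Funct. Anal. Appl. 3 (1969).

\bibitem{D} J. Dixmier, \emph{$C^\ast$-algebras}, North-Holland, 1977.

\bibitem{F} L. D. Faddeev, \emph{Operator anomaly for the Gauss law}, Phys. Lett. B 145 (1984).

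\bibitem{FHT} D. S. Freed, M. J. Hopkins and C. Teleman, \emph{Loop groups and twisted $K$-theory III}, Ann. of Math. 174 (2011).

\bibitem{Ha} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem{He} G. C. Hegerfeldt, \emph{G\aa rding domains and analytic vectors for quantum fields}, J. Math. Phys. 13 (1972).

\bibitem{HM} P. Hekmati and J. Mickelsson, \emph{Fractional loop group and twisted $K$-theory}, Comm. Math. Phys. 299 (2010).

\bibitem{HMSV1} P. Hekmati, M. K. Murray, V. S. Schlegel and R. F. Vozzo, \emph{A geometric model for odd differential $K$-theory}, Differential Geom. Appl. 40 (2015).

\bibitem{HMSV2} P. Hekmati, M. K. Murray, D. Stevenson and R. F. Vozzo, \emph{The Faddeev--Mickelsson--Shatashvili anomaly and lifting bundle gerbes}, Comm. Math. Phys. 319 (2013).

\bibitem{HMV} P. Hekmati, M. K. Murray and R. F. Vozzo, \emph{The general caloron correspondence}, J. Geom. Phys. 62 (2012).

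\bibitem{JN} B. Janssens and K.-H. Neeb, \emph{Positive energy representations of gauge groups I: Localization}, Memoirs of the European Mathematical Society, 2024.

\bibitem{K} S. Kakutani, \emph{On equivalence of infinite product measures}, Ann. of Math. 49 (1948).

\bibitem{KM} A. Kriegl and P. W. Michor, \emph{The convenient setting of global analysis}, Amer. Math. Soc., 1997.

\bibitem{L} T. A. Larsson, \emph{Why the Mickelsson--Faddeev algebra lacks unitary representations}, preprint, 2005.

\bibitem{MM} M.-P. Malliavin and P. Malliavin, \emph{Integration on loop groups I. Quasi invariant measures}, J. Funct. Anal. 93 (1990).

\bibitem{M1} J. Mickelsson, \emph{Chiral anomalies in even and odd dimensions}, Comm. Math. Phys. 97 (1985).

\bibitem{M2} J. Mickelsson, \emph{Current algebras and groups}, Plenum Press, 1989.

\bibitem{MR} J. Mickelsson and S. G. Rajeev, \emph{Current algebras in $d+1$ dimensions and determinant bundles over infinite-dimensional Grassmannians}, Comm. Math. Phys. 116 (1988).

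\bibitem{MS} M. K. Murray and D. Stevenson, \emph{Higgs fields, bundle gerbes and string structures}, Comm. Math. Phys. 243 (2003).

\bibitem{N1} K.-H. Neeb, \emph{Central extensions of infinite-dimensional Lie groups}, Ann. Inst. Fourier 52 (2002).

\bibitem{N2} K.-H. Neeb, \emph{On differentiable vectors for representations of infinite dimensional Lie groups}, J. Funct. Anal. 259 (2010).

\bibitem{NSZ} K.-H. Neeb, H. Salmasian and C. Zellner, \emph{Smoothing operators and $C^\ast$-algebras for infinite dimensional Lie groups}, Internat. J. Math. 28 (2017).

\bibitem{P} D. Pickrell, \emph{On the Mickelsson--Faddeev extension and unitary representations}, Comm. Math. Phys. 123 (1989).

\bibitem{PS} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.

\bibitem{Sha} E. T. Shavgulidze, \emph{A measure that is quasi-invariant with respect to the action of a group of diffeomorphisms of a finite-dimensional manifold}, Dokl. Akad. Nauk SSSR 303 (1988).

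\bibitem{Shi} H. Shimomura, \emph{Quasi-invariant measures on the group of diffeomorphisms and smooth vectors of unitary representations}, J. Funct. Anal. 187 (2001).

\bibitem{Z} C. Zellner, \emph{On the existence of regular vectors}, in: Representation theory, current trends and perspectives, Eur. Math. Soc., 2017.
\end{thebibliography}

\end{document}
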